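\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[parfill]{parskip}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\dBL}{d_{\mathrm{BL}}}

\title[Coulomb particles in a strong magnetic field]{Propagation of chaos for three-dimensional Coulomb particles in a strong magnetic field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We derive the strongly magnetised Vlasov--Poisson system from the Newton--Lorentz dynamics of $N$ point charges in $\R^3$. The interaction is the exact Coulomb force, with no cut-off and no noise. The result holds on every finite time interval and for every bounded, compactly supported initial density, provided that the magnetic field is at least $\sqrt N(\log N)^{18}$. It follows from a deterministic stability theorem, in which the exponent $1/2$ is optimal. The proof combines a confinement estimate based on action and reaction with a cascade of Wasserstein distances over transverse length scales.
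\end{abstract}
\maketitle

\section{Introduction}
Let $N$ identical point charges move in $\R^3$ under their mutual repulsion and a uniform magnetic field of strength $B$:
\begin{equation}\label{eq:particles}
\left\{\begin{aligned}
&\dot X_i=V_i,\qquad \dot V_i=F_i+B\,V_i\times e_3,\qquad i=1,\dots,N,\\
&F_i=\frac1N\sum_{j\ne i}K(X_i-X_j),\qquad K(x)=\frac{x}{|x|^3}.
\end{aligned}\right.
\end{equation}
We split positions and velocities into parts transverse and parallel to the field, writing $X_i=(Y_i,Z_i)$ and $V_i=(W_i,U_i)$ in $\R^2\times\R$. When $B$ is large each particle gyrates tightly about a field line. The density $f_t(x,u)$ of positions $x=(y,z)$ and parallel velocities $u$ should then solve the \emph{strongly magnetised Vlasov--Poisson system}
\begin{equation}\label{eq:limit}
\left\{\begin{aligned}
&\partial_tf+u\,\partial_zf+E\,\partial_uf=0,\qquad (x,u)\in\R^3\times\R,\\
&E=k*\rho,\qquad k(x)=\frac{z}{|x|^3},\qquad \rho=\int f\,du .
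\end{aligned}\right.
\end{equation}
Here $E$ is the parallel component of the three-dimensional Coulomb field of $\rho$, so all the field lines are coupled. Deriving \eqref{eq:limit} from \eqref{eq:particles} means showing that the empirical measure
\begin{equation*}
\mu^N_t=\frac1N\sum_{i=1}^N\delta_{(X_i(t),U_i(t))}
\end{equation*}
converges to $f_t$. For independent initial data this is \emph{propagation of chaos} \cite{Sz}.

The classical theory \cite{BH,Do,Sz} needs a Lipschitz kernel. Holding \cite{Ho} showed that H\"older kernels are admissible when the particles are driven by noise, and much rougher kernels have been treated since. The central example is the three-dimensional Coulomb force. For it, the available derivations of kinetic equations truncate the force, add noise, or assume that nearby particles have nearly equal velocities (see Section \ref{sec:prior}).

\textbf{Main result:} We prove quantitative propagation of chaos for \eqref{eq:particles} with \emph{none of these three modifications}, for all times, whenever $B\ge\sqrt N(\log N)^{18}$. The initial density need only be bounded and compactly supported. No symmetry, smallness or regularity is assumed.

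\emph{Deterministic data.} Randomness enters only through explicit conditions on the initial configuration.

\textbf{Main result:} The mean-field limit holds for \emph{every} configuration that satisfies these conditions. For this statement the exponent of $N$ is sharp: it is false if $B\le N^{1/2-\varepsilon}$.

The strong field is essential to our argument. We do not derive the unmagnetised Vlasov--Poisson system, and that problem remains open.

\subsection{Layout of the paper}
Section \ref{sec:results} states the results and Section \ref{sec:prior} relates them to earlier work. Section \ref{sec:particles} contains the a priori estimates on the particles. The two theorems are proved in Section \ref{sec:chaos} and the counterexample is built in Section \ref{sec:counter}. Appendix \ref{sec:appendix} treats the limit equation.

\subsection{Preliminaries}
Fix $T>0$ and $M\ge1$. Throughout, $f_0$ is a probability density on $\R^4$ with
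\begin{equation}\label{eq:f0}
f_0\le M,\qquad \operatorname{supp}f_0\subset\{|x|\le M,\ |u|\le M\}.
\end{equation}
Constants $C$ depend only on $M$, $T$ and the exponent $\delta$ appearing below.

If the initial positions are distinct then \eqref{eq:particles} has a unique global solution, by conservation of energy. A \emph{solution} of \eqref{eq:limit} is a curve $f_t$ with bounded $\rho$ that is the push-forward of $f_0$ by the flow of $\dot y=0$, $\dot z=u$, $\dot u=E_t(y,z)$. By Lemma \ref{lem:limit} there is exactly one. Its field is continuous, and on $[0,T]$
\begin{equation}\label{eq:fbounds}
\rho_t\le C,\qquad |E_t|\le C,\qquad \operatorname{supp}f_t\subset\{|y|\le M,\ |z|+|u|\le C\}.
\end{equation}

For a metric $d$ on $\R^4$ the Wasserstein distance is
\begin{equation*}
\mathcal W_d(\mu,\nu)=\min_\pi\int d(p,\bar p)\,d\pi=\sup_\varphi\int\varphi\,d(\mu-\nu),
\end{equation*}
where $\pi$ ranges over couplings and $\varphi$ over functions that are $1$-Lipschitz for $d$. We write $\mathcal W_1$ in the Euclidean case. Restricting further to $|\varphi|\le1$ defines the bounded Lipschitz distance $\dBL$.

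\section{Main results}\label{sec:results}
\subsection{Propagation of chaos}
\begin{theorem}[Propagation of chaos]\label{thm:chaos}
Let $(X_i(0),V_i(0))$ be i.i.d., with $|X_i(0)|,|V_i(0)|\le M$, and let $(X_i(0),U_i(0))$ have density $f_0$. Suppose that $B\ge\sqrt N(\log N)^{18}$ and put
\begin{equation*}
\kappa=\min\Big\{(B/\sqrt N)^{1/17},\ \exp\big(\tfrac13\sqrt{\log N}\big)\Big\}.
\end{equation*}
Then for every $\delta>0$,
\begin{equation*}
\mathbb E\sup_{t\le T}\dBL(\mu^N_t,f_t)\le C\kappa^{\delta-1}.
\end{equation*}
\end{theorem}
By exchangeability \cite[Proposition I.2.2]{Sz}, the law of $(X_i(t),U_i(t))_{i\le m}$ therefore converges weakly to $f_t^{\otimes m}$ for each fixed $m$.

\begin{remark}
In these units $N$ is of the order of the number of particles in a Debye sphere, and $B$ is the ratio of the cyclotron and plasma frequencies. The Larmor radius is $1/B$, and deflections of order one occur at distance $1/N$. The theorem covers the range $N^{1/2+\varepsilon}\le B\ll N$, in which the field is too weak to prevent such collisions from exchanging transverse and parallel energy.
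\end{remark}

\subsection{The deterministic mean-field limit}
Given an initial configuration and a parameter $\kappa\ge1$, write
\begin{equation*}
b_{ij}=|Y_i(0)-Y_j(0)|,\qquad \ell=\frac1{3\kappa\sqrt N}.
\end{equation*}
\begin{definition}\label{def:adm}
The configuration is \emph{$\kappa$-admissible} if:
\begin{enumerate}
\item[(A1)] $|X_i(0)|,|V_i(0)|\le M$, and $|X_i(0)-X_j(0)|\ge1/N$ for $i\ne j$;
\item[(A2)] $\#\{j:|Y_j(0)-y|\le r\}\le\kappa(1+Nr^2)$ for all $y\in\R^2$ and $r>0$;
\item[(A3)] $\mathcal W_1(\mu^N_0,f_0)\le\exp(-(\log\kappa)^2)$.
\end{enumerate}
A particle $i$ is \emph{isolated} if $b_{ij}>\ell$ for all $j\neq i$. Let $\G$ be the set of isolated particles, and define the weight of the others by
\begin{equation*}
\eta=\frac1N\sum_{i\notin\G}\Big(1+\frac1N\sum_{j:\,b_{ij}>\ell}b_{ij}^{-2}\Big).
\end{equation*}
\end{definition}

\begin{theorem}[Deterministic mean-field limit]\label{thm:det}
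Let $\log N\le\kappa\le\exp(\sqrt{\log N})$ and $B\ge\kappa^{17}\sqrt N$. For every $\kappa$-admissible configuration and every $\delta>0$,
\begin{equation*}
\sup_{t\le T}\dBL(\mu^N_t,f_t)\le C\kappa^\delta(\kappa^{-1}+\eta).
\end{equation*}
\end{theorem}

\begin{remark}
With $\kappa=\log N$, condition (A3) asks only for an initial error of at most $\exp(-(\log\log N)^2)$. At smaller scales the parallel positions and all the velocities may be correlated in any way compatible with (A1).
\end{remark}

\begin{remark}
Repulsion is needed only for the particles that are not isolated. If $\eta=0$, the same proof gives Theorem \ref{thm:det} for the attractive kernel $-K$, with $-k$ in \eqref{eq:limit}.
\end{remark}

We have not optimised the power of $\kappa$ in the condition on $B$. The power of $N$ cannot be lowered.

\begin{proposition}[Sharpness]\label{prop:counter}
Let $f_0$ be the uniform density on $[0,1]^4$, let $M=4$, and suppose that $0\le B_N\le N^{1/2-\varepsilon}$ for some $\varepsilon\in(0,1/2)$. Along a sequence $N\to\infty$ there are $(\log N)$-admissible configurations with $\eta=0$ for which
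\begin{equation*}
\liminf_{N\to\infty}\ \sup_{t\le T}\dBL(\mu^N_t,f_t)\ge\tfrac12 .
\end{equation*}
\end{proposition}
These configurations are very special. The proposition does not say that Theorem \ref{thm:chaos} fails for weaker fields.

\section{Prior work and discussion}\label{sec:prior}
\subsection{Rough interactions with noise}
Holding \cite{Ho} treats second order systems with H\"older kernels of exponent above $2/3$, using a law of large numbers that is uniform over vector fields. For the repulsive three-dimensional Coulomb force with velocity noise, the limit has been obtained on a short time interval by Bresch, Jabin and Soler \cite{BJS} and by Feng and Wang \cite{FW}. Nam and Nguyen \cite{NN} reach all sub-Coulomb forces with a noise that vanishes as $N\to\infty$.

\subsection{The noiseless case}
Hauray and Jabin \cite{HJ} allow forces of size $|x|^{-\alpha}$ with $\alpha<1$, and Jabin and Wang \cite{JW} allow all bounded forces. The duality method of Bresch, Duerinckx and Jabin \cite{BDJ} covers $K\in L^2_{\mathrm{loc}}$. Duerinckx and Jabin \cite{DJ} extended it to the planar Coulomb force, and explain why it cannot reach the Coulomb force in three dimensions. In that case the limit is known with a cut-off at distance $N^{-1/3+\varepsilon}$ \cite{LP} or $N^{-5/12+\varepsilon}$ \cite{FP}.

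Without a cut-off, Duerinckx and Serfaty \cite[Appendix]{Se} treat monokinetic data, for which the limit is a fluid equation. Han-Kwan and Iacobelli \cite{HI} use the same modulated energy method to derive the Euler equation, including in a planar gyrokinetic limit. In one dimension the Coulomb force is bounded, and Hauray \cite{Ha} proved a deterministic weak--strong stability estimate.

\subsection{Strong magnetic fields}
The strong field limit of the Vlasov--Poisson system was studied by Fr\'enod and Sonnendr\"ucker \cite{FS} and by Golse and Saint-Raymond \cite{GS}. These works start from the kinetic equation. We know of no published derivation of \eqref{eq:limit} from point charges.

\subsection{A cascade of distances}
As in \cite{Ho}, the proof separates consistency from stability. The difficulty here is that the two require different metrics.

\subsubsection{Heuristic description}
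The magnetic field keeps the transverse distances close to their initial values $b_{ij}$. This bounds the forces by a power of $\kappa$. It does not make the short range forces small: each dyadic range of $b_{ij}$ can exert a force of order one, if the particles line up in $z$.

There are two ways to estimate the pairs with $b_{ij}\approx R$. First, by action and reaction, such a pair changes a smooth observable in proportion to its relative velocity, and a fast pair is close only briefly. So these pairs are harmless for a metric that ignores transverse displacements of size $R$. Second, the particles can line up only if they are far from $f_t$ in a metric that does see such displacements.

No single metric is closed under these estimates. We use a sequence of distances $D_0\le D_1\le\dots\le D_J$ of increasing transverse resolution, and show that the growth of $D_n$ is driven by $D_{n+1}$. We have only a trivial bound on $D_J$. However, to reach $D_0$ an error must pass through $J$ successive time integrations, and this gains a factor $1/J!$.

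\subsubsection{Origins of the ingredients}
Symmetrising an odd kernel is classical for vortices \cite{Sc}. Lemma \ref{lem:cross} uses an interaction functional in the spirit of Glimm and Bony. Lemma \ref{lem:band} adapts the one-sided estimate of \cite{Ha}, and the anisotropic weight on positions comes from \cite{LP}. The iteration in $n$ resembles the abstract Cauchy--Kovalevskaya argument \cite{Ni}. A multiscale metric for first order systems appears in \cite{NS}. Transverse confinement by conservation laws goes back to O'Neil \cite{ON}, who uses angular momentum.

\subsection{Open questions}
Does Theorem \ref{thm:chaos} hold for weaker fields, and in particular for $B=0$ with the full Vlasov--Poisson system as the limit? Proposition \ref{prop:counter} shows that a proof would have to use more about the data than Definition \ref{def:adm}.

Our method also does not follow individual trajectories, since it allows neighbours to exchange parallel velocities. For this reason we do not identify the joint law of $(X_i,U_i)$ and $|W_i|$.

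\section{Estimates on the particle system}\label{sec:particles}
In this section and in the proof of Theorem \ref{thm:det} we work under the hypotheses of that theorem. As $\dBL\le2$, we may assume that $\kappa$ exceeds any constant depending on $M,T,\delta$. Since $N\ge\kappa^{\log\kappa}$, any fixed power of $\kappa$ is then smaller than any fixed positive power of $N$.

\subsection{Clusters}
Join $i$ and $j$ when $b_{ij}\le\ell$, and call the connected components \emph{clusters}.

\begin{lemma}\label{lem:sums}
Every cluster has at most $2\kappa$ particles. For every $i$, $r\ge\ell$ and $s\in\{1,3/2\}$,
\begin{equation*}
\frac1N\sum_{j:\,b_{ij}>\ell}b_{ij}^{-2}\le C\kappa^3,\qquad
\frac1N\sum_{j:\,\ell<b_{ij}\le r}b_{ij}^{-s}\le C\kappa\Big(r^{2-s}+\frac{\ell^{-s}}N\Big).
\end{equation*}
\end{lemma}
\begin{proof}
A larger cluster would contain a connected set of $\lfloor2\kappa\rfloor+1\le3\kappa$ particles. These lie in a disc of radius $3\kappa\ell=N^{-1/2}$, which contradicts (A2).

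By (A2), the shell $a<b_{ij}\le2a$ contributes at most $\kappa(a^{-s}/N+4a^{2-s})$, for any exponent $s>0$. Sum over $a=2^p\ell$. For $s=2$ there are at most $C\log N\le C\kappa$ non-empty shells, and $1/(N\ell^2)=9\kappa^2$.
\end{proof}

\subsection{Transverse confinement}
The forces inside a cluster may be very large. The next lemma shows that this does not matter, provided they are antisymmetric.

\begin{lemma}\label{lem:ladder}
Let $g_1,\dots,g_m\in C^1([0,T];\R)$ satisfy $\dot g_i=\phi_i+\sum_{j\ne i}\phi_{ij}$, where $\phi_{ij}=-\phi_{ji}$. Suppose that $|\phi_i|\le a$, and that $|\phi_{ij}|\le a$ whenever $|g_i-g_j|\ge\sigma$. Then
\begin{equation*}
|g_i(t)-g_i(0)|\le4m^3\gamma,\qquad\text{where }\gamma=\sigma+2m^2aT .
\end{equation*}
\end{lemma}
\begin{proof}
Let $s_1(t)\ge\dots\ge s_m(t)$ be the values $g_i(t)$ in decreasing order. Put $S_p=s_1+\dots+s_p$ and $H_p=\sup_{t\le T}(S_p(t)-S_p(0))\ge0$. Then $H_0=0$ and $H_m\le maT\le\gamma$.

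Fix $1\le p<m$ and a time $t$. On any interval where $s_p-s_{p+1}>\sigma$, the set of indices of the $p$ largest values is constant. The terms $\phi_{ij}$ within this set cancel, so $|\dot S_p|\le m^2a$ there. If the gap exceeds $\sigma$ throughout $[0,t]$, then $S_p(t)-S_p(0)\le m^2aT$. Otherwise let $t'\le t$ be the last time at which the gap is at most $\sigma$. Then $S_p(t)\le S_p(t')+m^2aT$. Since $S_{p-1}(0)+S_{p+1}(0)\le2S_p(0)$,
\begin{equation*}
2S_p(t')\le S_{p-1}(t')+S_{p+1}(t')+\sigma\le2S_p(0)+H_{p-1}+H_{p+1}+\sigma .
\end{equation*}
Taking the supremum over $t$ gives $2H_p\le H_{p-1}+H_{p+1}+\gamma$. By the discrete maximum principle,
\begin{equation*}
H_p\le\tfrac12\gamma p(m-p)+\gamma p/m\le m^2\gamma .
\end{equation*}

The hypotheses are invariant under reversing time on $[0,t]$, so also $S_p(0)-S_p(t)\le m^2\gamma$. Hence $|s_p(t)-s_p(0)|\le2m^2\gamma$ for every $p$. Each $g_i$ therefore stays in a fixed union of $m$ intervals of length $4m^2\gamma$. Being continuous, it stays in one connected component of this union.
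\end{proof}

\begin{proposition}[Confinement]\label{prop:confine}
For all $i$ and $t\le T$ we have $|Y_i(t)-Y_i(0)|\le\ell/4$. If $i\in\G$, then also
\begin{equation}\label{eq:isolated}
|F_i|\le C\kappa^3,\qquad |k(X_i-X_j)|\le\frac4{b_{ij}^2+(Z_i-Z_j)^2}\quad(j\ne i).
\end{equation}
\end{proposition}
\begin{proof}
Let $[0,T^*]\subset[0,T]$ be the largest interval on which the first claim holds. On it, $|Y_i-Y_j|\ge b_{ij}/2$ for $i,j$ in different clusters. By Lemma \ref{lem:sums}, the force $F_i^{\mathrm{ext}}$ exerted on $i$ from outside its cluster is at most $C\kappa^3$. This gives \eqref{eq:isolated} on $[0,T^*]$, and it remains to show that $T^*=T$.

Fix a cluster, of size $m\le2\kappa$. Its energy
\begin{equation*}
e=\frac12\sum_i|V_i|^2+\frac1{2N}\sum_{i\ne j}\frac1{|X_i-X_j|}
\end{equation*}
satisfies $e(0)\le C\kappa^2$ by (A1), and $\dot e=\sum_iV_i\cdot F_i^{\mathrm{ext}}\le C\kappa^3\sqrt{me}$. So $|V_i|\le C\kappa^4$.

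Let $Q(w_1,w_2)=(w_2,-w_1)$, and let $F_i^\perp$ be the transverse part of $F_i$. Then $\dot W_i=F_i^\perp+BQW_i$, so the guiding centre $G_i=Y_i+QW_i/B$ obeys
\begin{equation*}
\dot G_i=QF_i^\perp/B .
\end{equation*}
Put $\sigma=\ell\kappa^{-4}$. We have $|G_i-Y_i|\le C\kappa^4/B\le\sigma/4$. If $|G_i-G_j|\ge\sigma$ then $|X_i-X_j|\ge\sigma/2$, and the force between $i$ and $j$ is at most $4/(N\sigma^2)=36\kappa^{10}$.

As $K$ is odd, Lemma \ref{lem:ladder} applies to each coordinate of the $G_i$ in the cluster, with $a=C\kappa^{10}/B\le C\ell\kappa^{-6}$. It yields
\begin{equation*}
|Y_i(t)-Y_i(0)|\le\sigma+C\kappa^3(\sigma+\kappa^2a)\le C\ell/\kappa\le\ell/8
\end{equation*}
on $[0,T^*]$. By continuity, $T^*=T$.
\end{proof}

\subsection{Close encounters}
\begin{lemma}\label{lem:cross}
If $|\ddot\zeta|\le A$ on $[0,T]$, with $A\ge1$, and $0<b\le1$, then
\begin{equation*}
\int_0^T\frac{|\dot\zeta|}{b^2+\zeta^2}\,dt\le C\sqrt A\,b^{-3/2}.
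\end{equation*}
\end{lemma}
\begin{proof}
Let $v_0=\sqrt{Ab}$ and $s(v)=\max(-1,\min(1,v/v_0))$, so that $|v|\le v\,s(v)+v_0$. Let $g(\zeta)=b^{-1}\arctan(\zeta/b)$, so that $|g|\le\pi/(2b)$. The function $s(\dot\zeta)$ is $(A/v_0)$-Lipschitz in time. Integrating by parts, the left hand side is at most
\begin{equation*}
\int_0^Ts(\dot\zeta)\,\frac d{dt}g(\zeta)\,dt+\frac{v_0T}{b^2}\le\frac\pi b+\frac{\pi AT}{2bv_0}+\frac{v_0T}{b^2}.\qedhere
\end{equation*}
\end{proof}

\begin{corollary}\label{cor:collision}
Let $\ell\le r\le1$, and let $\sum'$ denote the sum over $i\ne j$ in $\G$ with $b_{ij}\le r$. Then
\begin{align*}
\frac1{N^2}{\sum}'\int_0^T|k(X_i-X_j)|\,\big(b_{ij}+|Z_i-Z_j|\big)\,dt&\le C\kappa\big(r+\kappa N^{-1/2}\big),\\
\frac1{N^2}{\sum}'\int_0^T|k(X_i-X_j)|\,|U_i-U_j|\,dt&\le C\kappa^{5/2}\big(r^{1/2}+\kappa^{3/2}N^{-1/4}\big).
\end{align*}
\end{corollary}
\begin{proof}
By \eqref{eq:isolated}, the first integrand is at most $8/b_{ij}$. By \eqref{eq:isolated} and Lemma \ref{lem:cross} with $\zeta=Z_i-Z_j$, the second integral is at most $C\kappa^{3/2}b_{ij}^{-3/2}$. Now sum using Lemma \ref{lem:sums}.
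\end{proof}

\section{Propagation of chaos}\label{sec:chaos}
\subsection{The deterministic case}
\begin{proof}[Proof of Theorem \ref{thm:det}]
The proof has six steps.

\textbf{Step 1. Scales and distances.} Set
\begin{equation*}
L=\log\kappa,\qquad J=\Big\lceil\frac L{\sqrt{\log L}}\Big\rceil,\qquad\lambda=\sqrt{JL},\qquad R_n=\kappa^{-5(n+1)}\quad(0\le n\le J).
\end{equation*}
As $\kappa\to\infty$ both $J$ and $\lambda$ are $o(L)$. So for large $\kappa$,
\begin{equation}\label{eq:scales}
1\le\lambda\le\kappa,\qquad R_J\ge e^{-L^2/10}\ge N^{-1/10}\ge\ell .
\end{equation}

We freeze all transverse positions, and freeze the non-isolated particles completely:
\begin{equation*}
(\xi_i(t),\hat U_i(t))=\begin{cases}\big((Y_i(0),Z_i(t)),\,U_i(t)\big),&i\in\G,\\ \big(X_i(0),\,U_i(0)\big),&i\notin\G.\end{cases}
\end{equation*}
Let $\varrho$ be a smooth probability density supported in $[-1/\kappa,1/\kappa]$ with $\|\varrho'\|_{L^1}\le C\kappa$. Define
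\begin{equation*}
\nu_t=\frac1N\sum_i\delta_{\xi_i(t)}\otimes\varrho(u-\hat U_i(t))\,du .
\end{equation*}
By Proposition \ref{prop:confine},
\begin{equation}\label{eq:munu}
\dBL(\mu^N_t,\nu_t)\le C(\kappa^{-1}+\eta).
\end{equation}

Introduce the metrics and distances
\begin{equation*}
d_n(p,\bar p)=\frac\lambda{R_n}|y-\bar y|+\lambda|z-\bar z|+|u-\bar u|,\qquad D_n(t)=\mathcal W_{d_n}(\nu_t,f_t).
\end{equation*}
Each $D_n$ is Lipschitz in $t$. By (A3) and \eqref{eq:scales}, $D_n(0)\le C/\kappa$. Transporting an optimal initial coupling does not change the transverse cost, and by \eqref{eq:isolated} the other coordinates move by at most $C\kappa^3$. Hence
\begin{equation}\label{eq:top}
D_J(t)\le C\kappa^4 .
\end{equation}

The $y$-marginals of $\nu_t$ and $f_t$ do not depend on $t$. They are supported in $\{|y|\le M\}$, and both satisfy
\begin{equation}\label{eq:discs}
\text{mass of any disc of radius }r\ \le\ Cr^2\qquad\text{for }r\ge R_J .
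\end{equation}
For $f_t$ this follows from \eqref{eq:f0}. For $\nu_t$, test against a $(1/r)$-Lipschitz cut-off of the disc and use $\mathcal W_1(\mu_0^N,f_0)\le R_J^3$.

\textbf{Step 2. Decomposition of the kernel.} Let $\chi$ be smooth and non-increasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put
\begin{equation*}
k_n(x)=\big(1-\chi(|y|/R_n)\big)k(x),\qquad q_0=k_0,\qquad q_l=k_l-k_{l-1}\quad(1\le l\le J).
\end{equation*}
The integral of $|x|^{-2}$ over $\{|y|\le2R_n\}$ is $CR_n$. So by \eqref{eq:fbounds},
\begin{equation}\label{eq:tail}
\big\|\,|k-k_n|*\rho_t\big\|_\infty+\big\|\,|q_{n+1}|*\rho_t\big\|_\infty\le CR_n\le C/\kappa .
\end{equation}

\begin{lemma}\label{lem:band}
Let $\pi$ be an optimal coupling of $\nu_t$ and $f_t$ for $d_n$. For $0\le l\le n$,
\begin{equation*}
\iint\big|q_l(x-x')-q_l(\bar x-\bar x')\big|\,d\pi(p,\bar p)\,d\pi(p',\bar p')\le\frac{CL}\lambda D_n(t).
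\end{equation*}
\end{lemma}
\begin{proof}
We first change the transverse argument. Put $R_{-1}=M$ and
\begin{equation*}
\omega(a)=(R_l+|a|)^{-2}\,1_{|a|\le3R_{l-1}},\qquad a\in\R^2 .
\end{equation*}
Only transverse arguments with $|a|\le2M$ occur. For these, $q_l(a,\zeta)$ vanishes unless $R_l\le|a|\le2R_{l-1}$, and there $|q_l|\le|a|^{-2}$ and $|\nabla_aq_l|\le C|a|^{-3}$. Use the gradient bound if $|a-\bar a|\le R_l$, and the bound on $|q_l|$ otherwise. In both cases,
\begin{equation*}
|q_l(a,\zeta)-q_l(\bar a,\zeta)|\le C\,\frac{|a-\bar a|}{R_l}\,\big(\omega(a)+\omega(\bar a)\big).
\end{equation*}
Take $a=y-y'$, $\bar a=\bar y-\bar y'$ and $\zeta=z-z'$. By \eqref{eq:discs} and a dyadic sum, any translate of $\omega$ has integral at most $CL$ against either $y$-marginal. So this change costs at most $CLR_l^{-1}\int|y-\bar y|\,d\pi$.

It remains to replace $z-z'$ by $\bar z-\bar z'$, with transverse argument $\bar y-\bar y'$. Let $e=|z-\bar z|$ and $e'=|z'-\bar z'|$. By symmetry it is enough to integrate over $\{e'\le e\}$. There the change is at most
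\begin{equation*}
\int_{-2e}^{2e}|\partial_zq_l(\bar x-\bar x'+se_3)|\,ds .
\end{equation*}
This bound involves the primed variables only through $\bar x'$, whose law is $\rho_t\le C$. Since $\int_\R|\partial_zk(a,\zeta)|\,d\zeta\le C|a|^{-2}$, its integral over the primed variables is at most
\begin{equation*}
Ce\int_{R_l\le|a|\le2R_{l-1}}|a|^{-2}\,da\le CLe .
\end{equation*}
The total is at most $CL\int(R_l^{-1}|y-\bar y|+|z-\bar z|)\,d\pi$, and $R_l\ge R_n$.
\end{proof}

\textbf{Step 3. Splitting the force.} Fix $0\le n<J$. For $i\in\G$ define the short range force
\begin{equation*}
S_i=\frac1N\sum_{j\in\G\setminus\{i\}}\chi(b_{ij}/R_{n+1})\,k(X_i-X_j),
\end{equation*}
and put $S_i=0$ for $i\notin\G$. For $i\in\G$ define $\epsilon_i$ by
\begin{equation*}
\dot U_i=S_i+\frac1N\sum_{j=1}^Nk_{n+1}(\xi_i-\xi_j)+\epsilon_i .
\end{equation*}
By Proposition \ref{prop:confine}, each $j\in\G$ contributes at most $C\ell R_J^{-3}/N$ to $|\epsilon_i|$, and each $j\notin\G$ contributes at most $5b_{ij}^{-2}/N$. By \eqref{eq:scales} and the definition of $\eta$,
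\begin{equation}\label{eq:eps}
\frac1N\sum_{i\in\G}|\epsilon_i|\le C(\kappa^{-1}+\eta).
\end{equation}

Fix $t<T$. For small $h>0$, let $\tilde\nu$ be defined like $\nu_{t+h}$, but with $\hat U_i(t+h)-hS_i(t)$ in place of $\hat U_i(t+h)$. Then
\begin{equation}\label{eq:triangle}
D_n(t+h)\le\mathcal W_{d_n}(\nu_{t+h},\tilde\nu)+\mathcal W_{d_n}(\tilde\nu,f_{t+h}).
\end{equation}
We estimate the first term by duality and the second by coupling. In the next two steps $N$ is fixed, and $o(h)$ refers to $h\downarrow0$.

\textbf{Step 4. Consistency: the short range force.} Let $\varphi$ be $1$-Lipschitz for $d_n$, and put $\psi(x,u)=\int\varphi(x,u+s)\varrho(s)\,ds$. Then $|\partial_u\psi|\le1$, and $\partial_u\psi$ is $C\kappa$-Lipschitz for $d_n$. So, uniformly in $\varphi$,
\begin{equation*}
\int\varphi\,d(\nu_{t+h}-\tilde\nu)=\frac hN\sum_{i\in\G}S_i\,\partial_u\psi(\xi_i,U_i)+o(h),
\end{equation*}
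with the sum evaluated at time $t$. Because $k$ is odd, the leading term equals
\begin{equation*}
\frac h{2N^2}\sum_{\substack{i,j\in\G\\ i\ne j}}\chi(b_{ij}/R_{n+1})\,k(X_i-X_j)\,\big(\partial_u\psi(\xi_i,U_i)-\partial_u\psi(\xi_j,U_j)\big).
\end{equation*}
Therefore
\begin{equation}\label{eq:consistency}
\mathcal W_{d_n}(\nu_{t+h},\tilde\nu)\le C\kappa\,h\,c_n(t)+o(h),
\end{equation}
where, with $\sum'$ as in Corollary \ref{cor:collision} for $r=2R_{n+1}$,
\begin{equation*}
c_n=\frac1{N^2}{\sum}'|k(X_i-X_j)|\Big(\frac\lambda{R_n}\big(b_{ij}+|Z_i-Z_j|\big)+|U_i-U_j|\Big).
\end{equation*}
We have $R_{n+1}/R_n=\kappa^{-5}$, $R_{n+1}\le\kappa^{-10}$ and $R_n\ge N^{-1/10}$. So that corollary gives
\begin{equation}\label{eq:cn}
\int_0^Tc_n\,dt\le C\big(\lambda\kappa^{-4}+\lambda\kappa^2N^{-2/5}+\kappa^{-5/2}+\kappa^4N^{-1/4}\big)\le C\kappa^{-2}.
\end{equation}

\textbf{Step 5. Stability: the remaining force.} Let $\pi$ be an optimal coupling of $\nu_t$ and $f_t$ for $d_n$. We view it as a law of triples $(i,s,\bar p)$, in which $i$ is uniform, $s$ is independent of $i$ with density $\varrho$, and $p=(\xi_i,\hat U_i+s)$.

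Move $p$ to $(\xi_i(t+h),\hat U_i(t+h)-hS_i(t)+s)$, and move $\bar p$ along the characteristics of \eqref{eq:limit}. This gives a coupling of $\tilde\nu$ and $f_{t+h}$, with unchanged transverse cost. Up to $o(h)$, the cost $d_n(p,\bar p)$ increases by at most $h$ times
\begin{equation*}
\begin{cases}
\lambda|u-\bar u|+\lambda/\kappa+\big|\int k_{n+1}(x-x')\,d\nu_t(p')-E_t(\bar x)\big|+|\epsilon_i|,&i\in\G,\\[1mm]
\lambda|\bar u|+|E_t(\bar x)|\le C\lambda,&i\notin\G .
\end{cases}
\end{equation*}

To estimate the difference of the fields, write $k_{n+1}=q_0+\dots+q_n+q_{n+1}$ and $k=q_0+\dots+q_n+(k-k_n)$. By Lemma \ref{lem:band}, the kernels $q_0,\dots,q_n$ contribute at most
\begin{equation*}
CJ\,\frac L\lambda D_n=C\lambda D_n
\end{equation*}
to its integral against $\pi$. By \eqref{eq:tail}, the kernel $k-k_n$ contributes at most $C/\kappa$.

The kernel $q_{n+1}$ contributes at most $\iint|q_{n+1}(x-x')|\,d\nu_t\,d\nu_t$. This quantity does not involve $\pi$, so we may estimate it with the optimal coupling for the \emph{finer} metric $d_{n+1}$. Lemma \ref{lem:band} and \eqref{eq:tail} give
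\begin{equation*}
\iint|q_{n+1}(x-x')|\,d\nu_t\,d\nu_t\le\frac{CL}\lambda D_{n+1}+\frac C\kappa .
\end{equation*}
The non-isolated particles have total mass at most $\eta$. Using also \eqref{eq:eps}, we obtain
\begin{equation}\label{eq:stability}
\mathcal W_{d_n}(\tilde\nu,f_{t+h})\le D_n+Ch\Big(\lambda D_n+\frac L\lambda D_{n+1}+\lambda(\kappa^{-1}+\eta)\Big)+o(h),
\end{equation}
with the right hand side evaluated at time $t$.

\textbf{Step 6. Iteration over scales.} By \eqref{eq:triangle}, \eqref{eq:consistency} and \eqref{eq:stability}, for almost every $t$,
\begin{equation*}
D_n'\le C_0\lambda D_n+\beta D_{n+1}+C\lambda(\kappa^{-1}+\eta)+C\kappa c_n,\qquad\beta=\frac{C_0L}\lambda,
\end{equation*}
where $C_0$ does not depend on $n$. Put $\tilde D_n(t)=e^{-C_0\lambda t}D_n(t)$. By \eqref{eq:cn} and the bound on $D_n(0)$,
\begin{equation*}
\tilde D_n(t)\le C\lambda(\kappa^{-1}+\eta)+\beta\int_0^t\tilde D_{n+1}(s)\,ds,\qquad0\le n<J .
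\end{equation*}
Iterating $J$ times and using \eqref{eq:top},
\begin{equation*}
\tilde D_0(t)\le C\lambda e^{\beta T}(\kappa^{-1}+\eta)+C\kappa^4\,\frac{(\beta T)^J}{J!}.
\end{equation*}
Now $\beta=C_0\sqrt{L/J}\le C_0(\log L)^{1/4}$. For large $\kappa$ it follows that
\begin{equation*}
\frac{(\beta T)^J}{J!}\le\Big(\frac{e\beta T}J\Big)^J\le L^{-J/2}\le\exp\big(-\tfrac12L\sqrt{\log L}\big)\le\kappa^{-5}.
\end{equation*}
Since $\lambda$ and $\beta$ are $o(L)$, we have $\lambda e^{(C_0\lambda+\beta)T}\le C\kappa^\delta$. Hence
\begin{equation*}
\sup_{t\le T}D_0(t)\le C\kappa^\delta(\kappa^{-1}+\eta).
\end{equation*}
Finally, $d_0$ dominates the Euclidean metric, so \eqref{eq:munu} completes the proof.
\end{proof}

\subsection{The random case}
\begin{proof}[Proof of Theorem \ref{thm:chaos}]
We may take $N$ large, so that $\kappa\ge(\log N)^{18/17}$. Then $\kappa$ and $B$ satisfy the hypotheses of Theorem \ref{thm:det}. The variables $X_i(0)$ and $Y_i(0)$ have bounded densities. In particular, (A1) fails with probability at most $CN^2N^{-3}$.

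For (A2), consider the grids of squares of side $r=2^pN^{-1/2}\le2$, with $p\ge0$. At most $CN$ of these squares meet $\{|y|\le M\}$. A disc of radius at most $r$ meets at most nine squares of side $r$, and (A2) is trivial for radii at least $1$. So (A2) holds if each square contains at most $\kappa Nr^2/36$ of the points $Y_i(0)$. The number of points in a square is binomial with mean at most $CNr^2$. By Chernoff's inequality, (A2) fails with probability at most $CN2^{-\kappa/36}\le C/N$.

For (A3), we have $\exp(-(\log\kappa)^2)\ge N^{-1/9}$. For a compactly supported law on $\R^4$, $\mathbb E\,\mathcal W_1(\mu^N_0,f_0)\le CN^{-1/4}$ by \cite[Theorem 1]{FG}. So (A3) fails with probability at most $CN^{-5/36}\le C/\kappa$.

Lastly, $1_{i\notin\G}\le\sum_{l\ne i}1_{b_{il}\le\ell}$, and an index $j$ with $b_{ij}>\ell$ differs from any $l$ with $b_{il}\le\ell$. Conditioning on $Y_i(0)$,
\begin{equation*}
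\mathbb E\eta\le CN\ell^2\big(1+\log(2M/\ell)\big)\le C\kappa^{-2}\log N\le C/\kappa .
\end{equation*}
Apply Theorem \ref{thm:det} on the event that the configuration is admissible, and use $\dBL\le2$ on its complement.
\end{proof}

\section{Counterexample}\label{sec:counter}
We arrange the particles in pairs that collide before they have had time to gyrate. Each collision turns transverse motion into parallel motion.

\begin{proof}[Proof of Proposition \ref{prop:counter}]
Let $N=2m^4$, $h=m^{-2}$ and $\tau=h/10$. For $a=(a_1,a_2)\in\{0,\dots,m^2-1\}^2$ put
\begin{equation*}
y_a=ha,\qquad z_a=\frac{a_1\bmod m}m,\qquad u_a=\frac{a_2\bmod m}m .
\end{equation*}
The empirical measure of the points $(y_a,z_a,u_a)$ is within $C/m$ of $f_0$ in $\mathcal W_1$.

Let $R_*$ be a Rutherford orbit, solving $R_*''=2K(R_*)$, with incoming velocity $2e_1$ and outgoing velocity $2e_3$. It satisfies $|R_*'|\le2$ and $|R_*(s)|\ge c(1+|s|)$, and $R_*'(s)$ approaches its limits at rate $O(1/|s|)$.

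We prescribe the configuration at time $\tau$, and solve \eqref{eq:particles} forwards and backwards. For each $a$ we place one pair with centre of mass $(y_a,z_a)$ and centre of mass velocity $u_ae_3$. Its relative position is $R_*(0)/N$ and its relative velocity is $R_*'(0)$. If $r(t)$ is the relative position of this pair at time $t$, put $R(s)=Nr(\tau+s/N)$.

Consider the largest subinterval of $[0,2\tau]$ around $\tau$ on which, for every $a$,
\begin{equation*}
|R-R_*|\le\tfrac12|R_*|,\qquad|R'|\le3,\qquad|Y_i-y_a|\le h/4\ \text{ for both particles of the pair}.
\end{equation*}
There the force on a particle from all the other pairs is at most $C\log N$. The magnetic force does no work and has no parallel component, so each centre of mass velocity changes by at most $C\tau\log N$.

The error $\Delta=R-R_*$ vanishes together with its derivative at $s=0$, and
\begin{equation*}
|\Delta''|\le\frac{C|\Delta|}{(1+|s|)^3}+\frac{C(B_N+\log N)}N .
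\end{equation*}
Now $|\Delta(s)|$ is at most $|s|$ times the supremum of $|\Delta'|$ between $0$ and $s$, and $(1+|s|)^{-2}$ is integrable. As $|s|\le N\tau\le\sqrt N$, Gr\"onwall's inequality gives
\begin{equation*}
|\Delta'|\le C(B_N+\log N)N^{-1/2}\le CN^{-\varepsilon}.
\end{equation*}
For large $N$ this strictly improves the three defining bounds, so they hold on all of $[0,2\tau]$.

At time $0$, the two members of each pair have transverse separation $2\tau(1+o(1))$, and their parallel velocities are $u_a+O(N^{-\varepsilon})$. All transverse distances are thus at least $cN^{-1/2}$, and $\mathcal W_1(\mu^N_0,f_0)\le C(N^{-\varepsilon}+N^{-1/4})$. For large $N$ the configuration is $(\log N)$-admissible, with $\eta=0$.

At time $2\tau$ the parallel velocities are $u_a\pm1+o(1)$. For $\varphi(x,u)=\min(1,\operatorname{dist}(u,[0,1]))$ we get $\int\varphi\,d\mu^N_{2\tau}\to\frac12$. On the other hand $\int\varphi\,df_{2\tau}\to0$, because $E$ is bounded and $\tau\to0$.
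\end{proof}

\appendix
\section{The limit equation}\label{sec:appendix}
\begin{lemma}\label{lem:limit}
Under \eqref{eq:f0}, equation \eqref{eq:limit} has a unique solution on $[0,T]$. Its field is continuous and it satisfies \eqref{eq:fbounds}.
\end{lemma}
\begin{proof}
If $\rho$ is bounded then $E$ is log-Lipschitz in $x$. Its flow then preserves Lebesgue measure and the coordinate $y$. Let $P(t)$ be the largest value of $|u|$ on the support of $f$ up to time $t$. Then $\rho_t\le2MP(t)$, and so
\begin{equation*}
|E_t|\le C\|\rho_t\|_\infty^{2/3}\le CP(t)^{2/3},\qquad P(t)\le M+C\int_0^tP(s)^{2/3}\,ds .
\end{equation*}
This gives \eqref{eq:fbounds}. The curve $t\mapsto\rho_t$ is then Lipschitz in $\mathcal W_1$. Splitting $k$ smoothly at radius $r$ yields $|E_t-E_s|\le C(r+|t-s|r^{-3})$, so $E$ has a modulus of continuity depending only on $M$ and $T$.

If $k$ is mollified, the equation has a solution by \cite{Do}, and the same bounds hold uniformly in the mollification. Along a subsequence the fields converge locally uniformly. The flows converge by Osgood's lemma, and the limit is a solution.

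The proof of Theorem \ref{thm:chaos} applies to any solution. So any two solutions are limits of the same empirical measures, and they coincide.
\end{proof}

\end{document}
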